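\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corA}{Corollary A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=2.6em,label=\textup{(\roman*)}}

\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
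\DeclareMathOperator{\tr}{tr}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\hs}{\mathrm{h}}
\newcommand{\ot}{\otimes}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\git}{/\!\!/}
\renewcommand{\phi}{\varphi}

\begin{document}
\title[Versal deformations of pairs over rational double points]
{Versal deformations of pairs over rational double points\\ and Hilbert schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

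\begin{abstract}
We give equations for the versal base of every pair (rational double point, maximal Cohen-Macaulay module). The module determines a dominant weight $\lambda$. The irreducible components of the base correspond to the dominant weights below $\lambda$, and each is normalised by a finite quotient of a family of Nakajima quiver varieties. If the singularity is kept fixed, the reduced base is the locus where the determinant is constant. By Cohen-Macaulay approximation we deduce that all Hilbert schemes of points on a surface with rational double points are reduced and vary flatly with the surface.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The purpose of this article is to compute the versal deformation of an arbitrary pair (rational double point, maximal Cohen-Macaulay module) and to apply the answer to Hilbert schemes of points.

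Let $A$ be the henselian local ring of a complex rational double point. It has a root system of rank $r$, with Cartan space $\fh$ and Weyl group $W$. By E.~Brieskorn's theorem \cite{bri} the versal base of $A$ is $\fh/W$. Let $M$ be a maximal Cohen-Macaulay (MCM) $A$-module. R.~Ile proved that the pair $(A,M)$ has a versal henselian deformation \cite[5.4]{ile}. Together with T.\,S.~Gustavsen he studied the deformations of the pair which come from a partial resolution, and used them to describe flops \cite{gi}. In general there are many more deformations, and the base has several components. For the fundamental module Ile found a smooth hyperplane section of dimension $r+2$, and a second component has been announced; see \cite[9.2--3]{ile} and \cite[5.11]{gi}. If $A$ is kept fixed, A.~Ishii determined the stratification of the reduced base by isomorphism type and resolved the closures of the strata \cite{ish}. We know of no earlier description of the versal base of a general pair.

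By the McKay correspondence $M\cong A^{u_0}\oplus\bigoplus_i M_i^{u_i}$, where $i$ runs through the vertices of the Dynkin diagram. We call $\lambda=\sum u_i\varpi_i$ the \emph{weight} of $M$. Here the $\varpi_i$ are the fundamental weights.

\begin{thm*}[Cf. \ref{cor.pair} and \ref{thm.comp}]
Let $M$ be an MCM $A$-module of weight $\lambda$ and let $D$ be the minimal versal base of the pair $(A,M)$.
\begin{enumerate}
\item The scheme $D\times_{\fh/W}\fh$ is the henselisation at the origin of the scheme of matrices $\phi(p)$, indexed by the paths $p$ in the doubled Dynkin diagram, which satisfy
\[
\phi(p)\phi(q)=\phi(p\rho q).
\]
Here $\rho$ is the deformed preprojective relation.
\item The irreducible components $D_\mu$ of $D$ correspond bijectively to the dominant weights $\mu\leq\lambda$. Each of them is generically reduced, dominates $\fh/W$, and has dimension $r+(\lambda,\lambda)-(\mu,\mu)$.
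\item The normalisation of $D_\mu$ is the henselisation of the family of quiver varieties $\fM(\lambda-\mu)\ra\fh$, divided by the stabiliser of $\mu$ in $W$.
\end{enumerate}
\end{thm*}

The equations in (i) were introduced by G.~Lusztig \cite{lus} for a different purpose, and A.~Malkin, V.~Ostrik and M.~Vybornov embedded the quiver varieties in their solution set \cite{mov}. We produce modules from solutions with the monad of P.\,B.~Kronheimer and H.~Nakajima \cite{kn}. What has to be shown is that this gives all deformations, including the scheme structure of the base and the deformations of $A$. The key step is Theorem \ref{thm.ext}, which says that the monad induces isomorphisms on all higher $\Ext$ groups. B.~Keller and S.~Scherotzke have computed the $\Ext$ groups of a graded analogue of Lusztig's algebra \cite{ks}.

\subsection*{Applications}
The versal base of a module over the fixed ring $A$ is usually not reduced. For the non-free module of rank one over the $A_1$ singularity it is $\Spec\CC[t]/(t^2)$. We show that all nilpotent elements come from the determinant, which is a line bundle on the punctured spectrum. Cohen-Macaulay approximation extends this to torsion-free modules.

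\begin{thmA}[Cf. \ref{thm.trace} and \ref{thm.det}]
Let $N$ be a finite torsion-free $A$-module. In the formal versal base of $N$, the closed subscheme where the determinant is constant equals the reduced base. It is smooth over the completion of a quiver variety of the same Dynkin type as $A$.
\end{thmA}

J.~Fogarty proved that the Hilbert schemes of points on a smooth surface are smooth \cite{fog}. For surfaces with rational double points, X.~Zheng proved irreducibility \cite{zhe}. A.~Craw, S.~Gammelgaard, \'A.~Gyenge and B.~Szendr\H{o}i described the underlying reduced scheme by a quiver variety of affine type \cite{cggs}. Craw and R.~Yamagishi showed that the reduced scheme is normal with canonical singularities, and proved reducedness for at most seven points \cite{cy}. We obtain reducedness for any number of points, and also flatness in families.

\begin{thmB}[Cf. \ref{thm.hilb}]
Let $\mathcal{Y}\ra S$ be a flat quasi-projective family of complex surfaces with at most rational double points. For every $n$ the morphism $\Hilb^n(\mathcal{Y}/S)\ra S$ is flat. Its fibres are reduced, normal and Gorenstein, with rational singularities.
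\end{thmB}

The announced description for the fundamental module is a special case of the main theorem.

\begin{corA}[Cf. \ref{cor.fund}]
Let $F$ be the fundamental module of $A$. The minimal versal base of $(A,F)$ has exactly two components. They have dimensions $r+2$ and $r$ and meet in dimension $r-1$.
\end{corA}

One natural question is left open. We give equations for $D$, but we do not decide whether $D$ is reduced over the discriminant.

\subsection*{Summary of the contents}
Section \ref{sec.prel} recalls the quiver description of rational double points and defines Lusztig's scheme. Section \ref{sec.monad} introduces the monad and compares cohomology. Versality is proved in Section \ref{sec.vers}, and the components are determined in Section \ref{sec.comp}. In Section \ref{sec.trace} we show that the nilradical of the special fibre is generated by traces. Section \ref{sec.det} relates these traces to the determinant by Cohen-Macaulay approximation. Section \ref{sec.hilb} contains the application to Hilbert schemes.

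The ground field is $\CC$. Modules are left modules unless otherwise stated, and paths are composed from right to left.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rational double points and Lusztig's scheme}\label{sec.prel}

Let $\Gamma\subset\mathrm{SL}_2(\CC)$ be a non-trivial finite group. Its McKay graph has vertex set $I\sqcup\{0\}$. The vertex $i$ corresponds to an irreducible representation of dimension $\delta_i$, and $0$ to the trivial one. The subgraph on $I$ is the Dynkin diagram. Let $\alpha_i\in\fh$ be the simple roots, with $(\alpha_i,\alpha_i)=2$. We identify $v\in\ZZ^I$ with $\sum v_i\alpha_i$, and write $\mu\leq\lambda$ if $\lambda-\mu\in\NN^I$. Put
\[
\tau_i=(\alpha_i,-),\qquad \tau_0=-\sum_{i\in I}\delta_i\tau_i,\qquad T=\CC[\fh]=\CC[\tau_i\mid i\in I].
\]
Let $\fh^\circ$ be the complement of the root hyperplanes. A bar denotes the fibre over $0\in\fh$, and $(-)^\hs$ denotes henselisation at the origin.

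Replace each edge of the McKay graph by two opposite arrows $h\colon s(h)\ra t(h)$ and $h^*$, and choose signs $\epsilon(h)=-\epsilon(h^*)=\pm1$. Let $\cE$ be the path algebra over $T$ modulo the relations
\[
\sum_{t(h)=i}\epsilon(h)hh^*=\tau_ie_i\qquad(i\in I\sqcup\{0\}).
\]
Put $\cA=e_0\cE e_0$ and $\cM_i=e_0\cE e_i$. All algebras are graded by giving the arrows degree $1$ and the $\tau_i$ degree $2$. The simple module at a vertex $i$ is denoted by $\CC_i$. For an $\cE$-module $Y$ there is a complex
\begin{equation}\label{eq.K}
K(Y)\colon\quad\bigoplus_i\cE e_i\ot_Te_iY\xrightarrow{\;d\;}\bigoplus_h\cE e_{t(h)}\ot_Te_{s(h)}Y\xrightarrow{\;d'\;}\bigoplus_i\cE e_i\ot_Te_iY
\end{equation}
in degrees $-1,0,1$, where
\[
d(p\ot y)=\sum_{t(h)=i}\epsilon(h)\big((p\ot h^*y)_h+(ph\ot y)_{h^*}\big),\qquad d'\big((p\ot y)_h\big)=ph\ot y-p\ot hy.
\]
We use the following standard facts; see \cite{cbh,cs,kro,kn}.
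\begin{enumerate}[label=(K\arabic*)]
\item The algebra $\cE$ is $T$-free and $\cA$ is commutative. We have $\bar\cE=e(\CC[x,y]\rtimes\Gamma)e$ for a full idempotent $e\in\CC\Gamma$, and $e_0$ is the averaging idempotent. In particular $\bar\cA=\CC[x,y]^\Gamma$. Put $A=\bar\cA^\hs$. The $M_i=\bar\cM_i^\hs$ are the indecomposable MCM $A$-modules. The map $\varpi_i\mapsto\det M_i$ identifies the weight lattice modulo the root lattice with the class group of $A$.
\item For an $\bar\cE$-module $Y$, the complex $K(Y)$ is the Koszul resolution of $Y$. The group $\Ext^n_{\bar\cE}(\CC_i,\bar\cE e_l)$ is $\CC$ for $(n,i)=(2,l)$ and zero otherwise.
\item The family $\Spec\cA\ra\fh$ is the pull-back along $\fh\ra\fh/W$ of the graded minimal versal deformation of $A$.
\item For $\tau\in\fh^\circ$ the fibre $X_\tau$ is smooth, and $c_1(\cM_i)\mapsto\varpi_i$ defines an isomorphism $m_\tau$ from $H^2(X_\tau,\ZZ)$ to the weight lattice. Under the identification $X_{w\tau}=X_\tau$ given by (K3) we have $m_{w\tau}=w\circ m_\tau$.
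\end{enumerate}
The last formula expresses that the monodromy is the reflection representation. It holds because $m_\tau$ takes the class of the symplectic form to a fixed non-zero multiple of $\tau$.

Let $\cC$ be the path algebra over $T$ of the doubled Dynkin diagram. Put
\[
\rho_i=\tau_ie_i-\sum_{t(h)=i,\;s(h)\neq0}\epsilon(h)hh^*,\qquad\rho=\sum_{i\in I}\rho_i\in\cC.
\]
The preprojective algebra $\Pi=\bar\cC/(\rho)=\bar\cE/(e_0)$ has finite dimension. For $\tau\in\fh^\circ$ the fibre of $\cC/(\rho)$ over $\tau$ is zero \cite{cbh}.

For each $i\in I$ adjoin to $\cC$ a vertex $i'$ and arrows $a_i\colon i'\ra i$ and $b_i\colon i\ra i'$, subject to
\[
a_ib_i=\rho_i.
\]
Call the resulting algebra $\cR$. Put $a=\sum a_i$, $b=\sum b_i$ and $f=\sum e_{i'}$. The words $a_ib_i$ do not overlap. Hence the paths which contain none of them form a $T$-basis of $\cR$. In particular \emph{Lusztig's algebra} $\cS=f\cR f$ is $T$-free, and
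\[
\cS=T^I\oplus b\,\cC a,\qquad(bpa)(bqa)=b\,p\rho q\,a.
\]

\begin{defn}
Let $U=\bigoplus_{i\in I}U_i$ with $\dim U_i=u_i$. \emph{Lusztig's scheme} $Z=Z(U)$ is the affine $T$-scheme of $\cS$-module structures on $U$. A point with values in a commutative $T$-algebra $B$ is a family of matrices $\phi(p)\in\Hom(U_{s(p)},U_{t(p)})\ot B$, extended $T$-linearly in $p\in\cC$, such that $\phi(p)\phi(q)=\phi(p\rho q)$.
\end{defn}

The ring $\cO(Z)$ is positively graded, with $\deg\phi(p)=\deg p+2$. Its origin is the semisimple module $U=\bigoplus\CC_{i'}^{u_i}$.

\begin{lem}\label{lem.fin}
The scheme $Z$ is of finite type, and $\cR f$ is a finite right $\cS$-module. Over $\fh^\circ$ we have $\cR f\cR=\cR$.
\end{lem}
\begin{proof}
Modulo the $\tau_i$ and decomposable elements, $\phi(p)$ depends only on the class of $p$ in $\Pi$. Likewise $\cC a/(\cC a\cdot b\,\cC a)\cong\cC/(\rho)\cong\cR/\cR f\cR$ has special fibre $\Pi$. The finiteness statements follow by the graded Nakayama lemma. The finite $T$-module $\cC/(\rho)$ has zero fibres over $\fh^\circ$, which gives the last statement.
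\end{proof}

The next lemma is well known; cf. \cite{mov}.

\begin{lem}\label{lem.comm}
\quad
\begin{enumerate}
\item $\bar\cA\cap[\bar\cE,\bar\cE]=0$.
\item Every path of positive length lies in $\bar\cC\rho+[\bar\cC,\bar\cC]$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The trace of $\bar\cE$ acting on $e_0\bar\cE$, taken over the fraction field of $\bar\cA$, restricts to the identity on $\bar\cA$.

(ii) Work in $\CC[x,y]\rtimes\Gamma$. For a linear form $\ell$ we have $[\ell,g\gamma]=(\ell-\gamma\ell)g\gamma$. If $\gamma\neq1$ then $1-\gamma$ is invertible on linear forms, so $g\gamma$ is a sum of commutators whenever $g$ is homogeneous of positive degree. Moreover, $g$ is congruent to its average $g'$ modulo commutators, and $g'$ is congruent to $|\Gamma|g'e_0$. By Morita invariance $\bar\cE/[\bar\cE,\bar\cE]$ is spanned by $\bar\cA$ in positive degrees. Hence $\Pi/[\Pi,\Pi]$ vanishes in positive degrees.
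\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cohomology of the monad}\label{sec.monad}

Let $Y$ be an $\cR$-module. Put $V_i=e_iY$ and $U_i=e_{i'}Y$ for $i\in I$, and put $V_0=0$. The arrows incident to $0$ act as zero. Define
\[
\Psi(Y)\colon\quad\bigoplus_{i\in I}\cE e_i\ot_TV_i\lra\bigoplus_h\cE e_{t(h)}\ot_TV_{s(h)}\;\oplus\;\bigoplus_{i\in I}\cE e_i\ot_TU_i\lra\bigoplus_{i\in I}\cE e_i\ot_TV_i
\]
in degrees $-1,0,1$. The maps are $d$ and $d'$ from \eqref{eq.K}, with the additional components $p\ot v\mapsto p\ot b_iv$ and $p\ot u\mapsto-p\ot a_iu$. We have $d'd(p\ot v)=p\ot\rho_iv$, so $\Psi(Y)$ is a complex. Moreover, $\Psi(Y)=\Psi(\cR)\ot_\cR Y$, and $\Psi(\cR)$ is a complex of graded projective right $\cR$-modules. By (K2),
\begin{equation}\label{eq.simple}
\Psi(\CC_i)=K(\CC_i)\simeq\CC_i[-1]\qquad\text{and}\qquad\Psi(\CC_{i'})=\bar\cE e_i\qquad(i\in I).
\end{equation}

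We will twice use minimal models. Over a non-negatively graded algebra which is semisimple in degree zero, consider a bounded complex of graded projective modules whose gradings are bounded below. It is the sum of a contractible complex and a minimal one. The terms of the minimal complex are determined by the cohomology obtained after tensoring with the graded simple modules.

\begin{prop}\label{prop.bimod}
There is a graded $\cA$-$\cS$-bimodule $\cB$, isomorphic to $\bigoplus_{i\in I}\bar\cM_i\ot_\CC e_{i'}\cS$ as a right module, with the following property. For every $\cR$-module $Y$, the complex $e_0\Psi(Y)$ has cohomology only in degree $0$, and this cohomology is naturally isomorphic to $\cB\ot_\cS fY$.
\end{prop}
\begin{proof}
By \eqref{eq.simple}, $e_0\Psi(\CC_i)$ is acyclic and $e_0\Psi(\CC_{i'})=\bar\cM_i$. Thus the minimal model of the complex of right modules $e_0\Psi(\cR)$ is $\bigoplus\bar\cM_i\ot_\CC e_{i'}\cR$, placed in degree $0$. Put $\cB=H^0(e_0\Psi(\cR))f$. The natural map $\cB\ot_\cS fY\ra H^0(e_0\Psi(\cR))\ot_\cR Y$ is bijective, since this is true with $e_{i'}\cR$ in place of $H^0(e_0\Psi(\cR))$.
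\end{proof}

Write $\Phi=\cB\ot_\cS-$. This is an exact functor from $\cS$-modules to $\cA$-modules, and $\Phi(\CC_{i'})=\bar\cM_i$.

\begin{thm}\label{thm.ext}
For all $j,l\in I$ and $n\geq1$, the functor $\Phi$ induces an isomorphism
\[
\Ext^n_{\bar\cS}(\CC_{j'},\CC_{l'})\xrightarrow{\;\simeq\;}\Ext^n_{\bar\cA}(\bar\cM_j,\bar\cM_l).
\]
\end{thm}
\begin{proof}
For a bounded above complex $Y$ of $\bar\cR$-modules, $\Psi$ induces maps of morphisms in derived categories
\[
\theta^n(Y)\colon\Hom_{\bar\cR}(Y,\CC_{l'}[n])\lra\Hom_{\bar\cE}(\Psi Y,\bar\cE e_l[n]).
\]
The basis of $\bar\cR$ shows that $0\ra e_l\bar\cR\xrightarrow{b_l}e_{l'}\bar\cR\ra\CC_{l'}\ra0$ is an exact sequence of right modules. Hence, for a module $Y$, the complex $\mathbf{R}\!\Hom_{\bar\cR}(Y,\CC_{l'})$ is dual to $b_l\colon V_l\ra U_l$.

\emph{Step 1: $\theta^n(Y)$ is bijective for all $n$ if $f$ annihilates the cohomology of $Y$.}
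First let $Y=\CC_i$ with $i\in I$. By the above, (K2) and \eqref{eq.simple}, both sides vanish unless $(n,i)=(1,l)$, and in that case both have dimension one. The source is then generated by the extension of $\CC_l$ by $\CC_{l'}$ in which $b_l=1$. Its image is the chain map $K(\CC_l)\ra\bar\cE e_l[1]$ given by the identity in degree $-1$. This map is not null-homotopic, since $K(\CC_l)$ is minimal. So the claim holds for $\CC_i$.

A module annihilated by $f$ is a $\Pi$-module. It therefore has a finite filtration whose quotients are direct sums of the $\CC_i$. The claim follows for complexes with bounded cohomology. It follows in general because, for fixed $n$, neither side changes when $Y$ is truncated sufficiently far to the left.

\emph{Step 2: $\Psi(\bar\cR f)$ is homotopy equivalent to a complex of direct sums of copies of $\bar\cE e_0$.}
By the remark on minimal models it suffices to show that, for $i\in I$, the complex
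\[
e_i\bar\cR f\lra\bigoplus_{t(h)=i}e_{s(h)}\bar\cR f\;\oplus\;e_{i'}\bar\cR f\lra e_i\bar\cR f
\]
is exact, where $e_0\bar\cR f=0$. We have $e_i\bar\cR f=e_i\bar\cC a$ and $e_{i'}\bar\cR f=\CC e_{i'}\oplus b_i\bar\cC a$. One component of the first map is an isomorphism onto $b_i\bar\cC a$. So the first map is injective, with cokernel $\bigoplus e_{s(h)}\bar\cC a\oplus\CC e_{i'}$. This cokernel maps isomorphically to $e_i\bar\cC a$, because a path in $e_i\bar\cC a$ is either $a_i$ or has a unique last arrow $h$.

\emph{Step 3.}
Let $P\ra\CC_{j'}$ be a free resolution over $\bar\cS$ and put $Y=\bar\cR f\ot_{\bar\cS}P$. The cone of the natural map $Y\ra\CC_{j'}$ has cohomology annihilated by $f$. Both the source and the target of $\theta^n(\CC_{j'})$ vanish for $n\neq0$. By Step 1 and the long exact sequences, $\theta^n(Y)$ is bijective for $n\geq1$.

By adjunction, the source of $\theta^n(Y)$ is $\Ext^n_{\bar\cS}(\CC_{j'},\CC_{l'})$. By Step 2, multiplication by $e_0$ identifies its target with $\Hom_{\bar\cA}(e_0\Psi Y,\bar\cM_l[n])$. Finally, $e_0\Psi Y\simeq\Phi(P)\simeq\bar\cM_j$ by Proposition \ref{prop.bimod}, and under these identifications $\theta^n(Y)$ is the map induced by $\Phi$.
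\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Versal deformations of pairs}\label{sec.vers}

We use the deformation functors of \cite[Sec.~5]{ile}. The functor $\Def_{(A,M)}$ deforms both the algebra and the module. In $\Def^{\cA}_M$ the base is a $T$-algebra and the algebra is the pull-back of $\cA^\hs$. In $\Def^A_M$ the algebra deforms trivially. A (formally) versal element is \emph{minimal} if it induces a bijection on relative tangent spaces.

Since $\Ext^n_A(M,A)=0$ for MCM modules $M$ and $n>0$, adding a free summand is smooth and bijective on tangent spaces. We therefore assume from now on that
\[
M=\bigoplus_{i\in I}M_i\ot U_i,\qquad\lambda=\sum_{i\in I}u_i\varpi_i.
\]
Let $\cN=\Phi(U\ot\cO(Z))$ be the image of the universal $\cS$-module. By Proposition \ref{prop.bimod} it is a graded $\cA\ot_T\cO(Z)$-module which is free over $\cO(Z)$, and its fibre at the origin henselises to $M$. It is finite by the graded Nakayama lemma.

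\begin{lem}\label{lem.obs}
Let $B'\ra B$ be a small extension of local artinian $T$-algebras supported at $0$, with kernel $J$. Let $Y$ be a $B$-flat $\cS\ot_TB$-module with closed fibre $U$. Then $\Phi$ takes the obstruction to lifting $Y$ to $B'$ to the obstruction to lifting $\Phi(Y)$. It is also compatible with the actions of $\Ext^1$ on the sets of liftings.
\end{lem}
\begin{proof}
Choose a surjection $P\ra Y$ from a $B'$-flat $\cS\ot_TB'$-module, with kernel $K$. The exact sequence
\[
0\ra J\ot U\lra K/JK\lra P/JP\lra Y\ra0
\]
defines a class in $\Ext^2_{\cS\ot B}(Y,J\ot U)\cong\Ext^2_{\bar\cS}(U,U)\ot J$. Any two choices of $P$ are dominated by a free module, so the class does not depend on $P$. For free $P$ it is the usual obstruction; cf. \cite[2.7, 2.9]{ile}. The group $\Ext^1_{\bar\cS}(U,U)\ot J$ acts on the liftings by Baer sum. The same description holds over $\cA$. Now $\Phi$ is exact, commutes with base change and preserves flatness over $B'$. Hence it respects both constructions.
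\end{proof}

\begin{thm}\label{thm.vers}
The family $\cN$ over $Z$ is a minimal formally versal element for $\Def^{\cA}_M$.
\end{thm}
\begin{proof}
Henselisation does not change the higher $\Ext$ groups of the $\bar\cM_i$, since these are supported at the origin. Let $B'\ra B$ be a small extension, let $\phi\in Z(B)$ lie over the origin, and let $\cN'$ be a lifting of $\Phi(\phi)$ to $B'$. The obstruction to lifting $\phi$ maps to zero, so it vanishes by Theorem \ref{thm.ext}. Thus $\phi$ lifts. Since $\Phi$ is surjective on $\Ext^1$, the lifting can be modified so that its image is isomorphic to $\cN'$ as a lifting of $\Phi(\phi)$. It is free over $B'$, and by lifting the given bases we obtain a point of $Z(B')$. This proves formal versality.

The elements $bpa$ act as zero on $U$, so the tangent space of $\bar Z$ at the origin is $\Ext^1_{\bar\cS}(U,U)$. Minimality now follows from Theorem \ref{thm.ext}.
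\end{proof}

\begin{cor}\label{cor.pair}
Let $D$ be the minimal versal base of $\Def_{(A,M)}$. There is an isomorphism $Z^\hs\cong D\times_{\fh/W}\fh^\hs$ over $\fh$ under which $\cN$ is the pull-back of the versal module. In particular $W$ acts on $Z^\hs$ with quotient $D$, and $\bar Z^\hs$ is the minimal versal base of $\Def^A_M$.
\end{cor}
\begin{proof}
Let $\cA'$ be the minimal versal deformation of $A$ over $(\fh/W)^\hs$. By \cite[5.5]{ile} the functor $\Def^{\cA'}_M$ has a minimal versal element, with base $D'$ say. As $\cA'$ is versal, the element over $D'$ is versal for the pair. Every derivation of $A$ lifts to a $\Gamma$-invariant derivation of $\CC[x,y]^\hs$, and therefore to $M$. So the map $\Der_\CC(A)\ra\Ext^1_A(M,M)$ in the long exact sequence \cite[2.10]{ile} is zero. Hence the element over $D'$ is also minimal for the pair, and $D'=D$.

By (K3) and versality, $\cN$ is induced by a map $Z^\hs\ra D\times_{\fh/W}\fh^\hs$. Both sides carry minimal formally versal elements for $\Def^{\cA}_M$. So the map is an isomorphism on completions, and hence an isomorphism of henselian algebraic germs.
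\end{proof}

\begin{ex}
In type $A_1$ the Dynkin diagram has no arrows and $\rho=\tau$. So $Z$ is the scheme of pairs $(X,\tau)$ with $X\in\End(U)$ and $X^2=\tau X$. Its components are indexed by the rank of the idempotent $X/\tau$. The Weyl group acts by $(X,\tau)\mapsto(X-\tau,-\tau)$.
\end{ex}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Components of the versal base}\label{sec.comp}

Let $v\in\NN^I$ and let $V=\bigoplus V_i$ have dimension vector $v$. Let $\Rep(v)$ be the $T$-scheme of $\cR$-module structures on $V\oplus U$. Put
\[
G_v=\prod_{i\in I}\GL(V_i),\qquad\fM(v)=\Rep(v)\git G_v.
\]
The fibres of $\fM(v)\ra\fh$ are Nakajima's affine quiver varieties \cite{nak94}, here with their natural scheme structure. Restriction to $U$ defines a map $\iota_v\colon\fM(v)\ra Z$.

We recall the fundamental theorems of invariant theory for quivers; cf. \cite{lbp}. Consider the polynomial ring in the entries of the matrices $h$, $a_i$, $b_i$ on $V\oplus U$, with no relations imposed.
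\begin{enumerate}[label=(I\arabic*)]
\item Its $G_v$-invariants are generated by the entries of the matrices $bpa$ and by the traces $\tr_V(c)$. Here $p$ runs through the paths of the doubled Dynkin diagram, and $c$ through its closed paths of positive length up to rotation.
\item These generators satisfy no relation of degree at most $\min_iv_i$.
\item Put $m=ab-\rho$, with $\tau=0$. The invariants in the ideal of the entries of $m$ form the ideal generated by the entries of the $bpmqa$ and by the $\tr_V(pm)$.
\end{enumerate}
To get (I3), apply (I1) to the quiver with an extra loop at each vertex of $I$, take the invariants which are linear in the loops, and substitute $m$.

\begin{lem}\label{lem.cover}
\quad
\begin{enumerate}
\item Each $\iota_v$ is a closed immersion.
\item Over $\fh^\circ$, the scheme $Z$ is the disjoint union of the $\fM(v)$ and is smooth over $\fh^\circ$.
\item Every closed point of $Z$ lies in the closure of $\fM(v)|_{\fh^\circ}$ for some $v$.
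\end{enumerate}
\end{lem}
\begin{proof}
(i) By the graded Nakayama lemma we may put $\tau=0$. By Lemma \ref{lem.comm}, a closed path $c$ of positive length is congruent to some $p\rho$ modulo commutators. Then $\tr_V(c)=\tr_V(pab)=\tr\phi(p)$. So $\iota_v^*$ is surjective by (I1). This statement is due to \cite{mov}.

For (ii) and (iii), let $Y$ be a finite-dimensional $\cR$-module in $\Rep(v)$ which has no non-zero submodule annihilated by $f$. An endomorphism of $Y$ which vanishes on $fY$ is zero. So the stabiliser of $Y$ in $G_v$ is trivial. The equations of $\Rep(v)$ say that the moment map of $G_v$ takes the value $\tau$, and a moment map is submersive at points with trivial stabiliser. Hence $\Rep(v)\ra\fh$ is smooth at $Y$.

(ii) Over $\fh^\circ$, Lemma \ref{lem.fin} shows that $Y\mapsto fY$ is a Morita equivalence. Thus the universal $\cS$-module over $Z|_{\fh^\circ}$ extends uniquely to a locally free $\cR$-module. Its dimension vector is locally constant. Together with (i) this gives the decomposition. Smoothness follows from the previous paragraph, since $G_v$ acts freely.

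(iii) A closed point of $Z$ is an $\cS$-module structure on $U$. The module $\cR f\ot_\cS U$ has finite dimension by Lemma \ref{lem.fin}. Let $Y$ be its quotient by the largest submodule annihilated by $f$. Then $fY=U$. By smoothness, $Y$ lies in the closure of $\Rep(v)|_{\fh^\circ}$.
\end{proof}

\begin{lem}\label{lem.dom}
Suppose $\mu=\lambda-v$ is dominant. Then $\fM(v)\ra\fh$ is flat, and its fibres are integral and normal of dimension $(\lambda,\lambda)-(\mu,\mu)$.
\end{lem}
\begin{proof}
We apply results of W.~Crawley-Boevey. Regard the framing as one extra vertex $\infty$ of dimension $1$, joined to $i$ by $u_i$ edges. For a dimension vector $\beta$ put $p(\beta)=1-q(\beta)$, where $q$ is the Tits form. Suppose $p(\beta)>\sum p(\beta_t)$ for every decomposition of $\beta$ into two or more non-zero vectors. By \cite[1.2, 5.6]{cb1}, the fibre of the moment map over any parameter orthogonal to $\beta$ is then a reduced and irreducible complete intersection of the expected dimension. Its quotient has dimension $2p(\beta)$, and is normal by \cite{cb2}.

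In our case $\beta=(1,v)$, and
\[
2p(1,v')=(\lambda,\lambda)-(\lambda-v',\lambda-v'),\qquad 2p(0,\gamma)=2-(\gamma,\gamma)\leq0\quad(\gamma\neq0).
\]
A decomposition of $\beta$ has one term $(1,v-\gamma)$ with $0\neq\gamma\in\NN^I$, and all its other terms have $p\leq0$. Since $\mu$ is dominant,
\[
2p(1,v)-2p(1,v-\gamma)=2(\mu,\gamma)+(\gamma,\gamma)>0.
\]
So the hypothesis holds. The fibres of $\Rep(v)\ra\fh$ are complete intersections of the expected dimension. Hence this map is flat, and so is $\fM(v)\ra\fh$.
\end{proof}

For a weight $\mu$, let $Z_\mu$ be the closure of $\fM(\lambda-\mu)|_{\fh^\circ}$ in $Z$. It is empty unless $\mu\leq\lambda$. It is a cone, so it is determined by its germ at the origin. If $\mu\leq\lambda$ is dominant, Lemma \ref{lem.dom} shows that $Z_\mu=\fM(\lambda-\mu)$ is a normal variety.

The multiplicity of $\cM_i$ in the Euler characteristic of the monad $e_0\Psi(Y)$, for $Y$ in $\Rep(v)$ and $i\in I$, is
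\begin{equation}\label{eq.mult}
u_i+\sum_{t(h)=i}v_{s(h)}-2v_i=(\lambda-v,\alpha_i).
\end{equation}

\begin{lem}\label{lem.weyl}
We have $w(Z_\mu^\hs)=Z_{w\mu}^\hs$ for all $w\in W$.
\end{lem}
\begin{proof}
Let $z\in Z_\mu$ lie over $\tau\in\fh^\circ$. By \eqref{eq.mult} and (K4), $m_\tau(c_1(\cN_z))=\mu$. The isomorphism in Corollary \ref{cor.pair} gives an isomorphism of analytic germs of families. So, for $z$ close to the origin, $\cN_z$ and $\cN_{wz}$ are isomorphic on the Milnor fibre in $X_\tau=X_{w\tau}$. The family is weighted homogeneous, so the Milnor fibre is a deformation retract of $X_\tau$. Hence $m_{w\tau}(c_1(\cN_{wz}))=w\mu$ by (K4), and $wz\in Z_{w\mu}$. Now take closures.
\end{proof}

\begin{thm}\label{thm.comp}
Let $M$ be an MCM $A$-module of weight $\lambda$, and let $D$ be the minimal versal base of $(A,M)$.
\begin{enumerate}
\item The irreducible components of $Z$ are the $Z_\mu$, where $\mu$ runs through the weights of the irreducible representation of highest weight $\lambda$.
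\item The irreducible components of $D$ are the images $D_\mu$ of the $Z_\mu^\hs$ for dominant $\mu\leq\lambda$, and these are distinct. Each $D_\mu$ is generically reduced, dominates $\fh/W$, and has dimension $r+(\lambda,\lambda)-(\mu,\mu)$.
\item The normalisation of $D_\mu$ is $\fM(\lambda-\mu)^\hs/W_\mu$, where $W_\mu$ is the stabiliser of $\mu$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{lem.cover}, the $Z_\mu$ cover $Z$ and are disjoint over $\fh^\circ$. By Lemmas \ref{lem.dom} and \ref{lem.weyl}, $Z_\mu$ is non-empty exactly when the dominant $W$-conjugate of $\mu$ is $\leq\lambda$. In that case $Z_\mu^\hs$ is normal and hence irreducible. This gives (i).

The components of $D=Z^\hs/W$ correspond to the $W$-orbits of components of $Z^\hs$. The map $Z^\hs\ra D$ is finite, and it is a $W$-torsor over $\fh^\circ/W$. So (ii) follows from Lemmas \ref{lem.cover}(ii) and \ref{lem.dom}. Finally, $Z_\mu^\hs/W_\mu\ra D_\mu$ is finite and birational with normal source, which gives (iii).
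\end{proof}

\begin{rem}
It follows that $D$ is irreducible if and only if $\lambda$ is zero or minuscule, that is, if and only if the non-free part of $M$ has rank at most one. For $\mu=\lambda$ we get $\fM(0)=\fh$. The component $D_\lambda$ is thus normalised by $(\fh/W_\lambda)^\hs$, the base which occurs in the theory of simultaneous partial resolution. It has strictly smaller dimension than every other component.
\end{rem}

The fundamental module is the middle term of the non-split sequence $0\ra A\ra F\ra\fm_A\ra0$. By (K2) it equals $\bigoplus_{s(h)=0}M_{t(h)}$, so its weight is the highest root $\theta=\sum_{i\in I}\delta_i\alpha_i$.

\begin{cor}\label{cor.fund}
The minimal versal base of $(A,F)$ has two components $D_0$ and $D_\theta$. They have dimensions $r+2$ and $r$, and $D_0\cap D_\theta$ has dimension $r-1$.
\end{cor}
\begin{proof}
The dominant weights $\mu\leq\theta$ are $0$ and $\theta$. The component $Z_\theta\cong\fh$ is given by $\phi=0$. On $Z_0$ we have $\tr\phi(1)=\tr_V(\rho)=(\tau,\theta)$, so $Z_0\cap Z_\theta$ lies in the hyperplane $(\tau,\theta)=0$. Conversely, if $(\tau,\theta)=0$, there is a $\cC/(\rho)$-module of dimension vector $\theta$ over $\tau$, since $\theta$ is a root \cite[3.3]{cb1}. It gives a point of $Z_0$ with $a=b=0$. So $Z_0\cap Z_\theta$ is the whole hyperplane. As $Z_0^\hs$ is $W$-stable, the image of this intersection is $D_0\cap D_\theta$.
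\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Traces and nilpotent elements}\label{sec.trace}

In this section $\tau=0$. Let $\nu$ be the smallest dominant weight with $\nu\leq\lambda$. It is zero or minuscule. Let $\ft\subset\cO(\bar Z)$ be the ideal generated by the functions
\[
\tr\phi(p)\qquad\text{for all $p\in\bar\cC$ with $p\rho\in[\bar\cC,\bar\cC]$}.
\]
Since $\tr\phi(p)=\tr_V(p\rho)$ on $\Rep(v)$, the ideal $\ft$ vanishes on every $\bar\fM(v)$. Adding the simple modules $\CC_i$ shows that $\bar\fM(v)\subseteq\bar\fM(v')$ as subschemes of $\bar Z$ when $v\leq v'$.

We need the following theorem of J.~Weyman \cite{wey}; see also \cite{mwy}. The scheme of square matrices $X$ with $X^2=0$ and with the characteristic polynomial of a nilpotent matrix is reduced. In characteristic zero this scheme is defined by $X^2=0$ and $\tr X=0$.

\begin{lem}\label{lem.vertex}
If $(\lambda-v,\alpha_i)<0$, then $v_i>0$ and $\bar\fM(v-\alpha_i)=\bar\fM(v)$ as schemes.
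\end{lem}
\begin{proof}
Put $\tilde U=U_i\oplus\bigoplus_{t(h)=i}V_{s(h)}$. By \eqref{eq.mult} the hypothesis says that $\dim\tilde U<2v_i$. The arrows at $i$ combine to maps $\alpha\colon\tilde U\ra V_i$ and $\beta\colon V_i\ra\tilde U$, and the relation at $i$ reads $\alpha\beta=0$. The other relations involve these arrows only through $X=\beta\alpha$.

The quotient of the scheme $\{\alpha\beta=0\}$ by $\GL(V_i)$ is a closed subscheme of $\End(\tilde U)$. It is contained in $O=\{X^2=0,\ \tr X=0\}$. It contains every square-zero matrix of rank at most $v_i$, and hence every point of $O$. Since $O$ is reduced, the quotient equals $O$. The same holds with $v_i-1$ in place of $v_i$, because $v_i-1\geq\lfloor\frac12\dim\tilde U\rfloor$.

Taking invariants commutes with imposing invariant equations. So the quotients of $\overline{\Rep}(v)$ and $\overline{\Rep}(v-\alpha_i)$ by the general linear group at $i$ coincide. Now divide by the remaining factors of $G_v$.
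\end{proof}

\begin{thm}\label{thm.trace}
The ideal $\ft$ is the nilradical of $\cO(\bar Z)$, and it defines the subscheme $\bar\fM(\lambda-\nu)$.
\end{thm}
\begin{proof}
By repeated use of Lemma \ref{lem.vertex}, each $\bar\fM(v)$ equals $\bar\fM(\lambda-\mu)$ for some dominant $\mu\leq\lambda$. It is therefore contained in $\bar\fM(\lambda-\nu)$, with equality if $v\geq\lambda-\nu$. By Lemma \ref{lem.cover}(iii), $\bar\fM(\lambda-\nu)$ contains all closed points of $\bar Z$. It is reduced by Lemma \ref{lem.dom}. Hence it equals $\bar Z_{\mathrm{red}}$.

It remains to show that $\cO(\bar Z)/\ft\ra\cO(\bar\fM(v))$ is injective in degrees at most $\min_iv_i$. Let $\Theta$ be the polynomial ring on symbols for the generators in (I1). Define a graded surjection $\Theta\ra\cO(\bar Z)/\ft$ by
\[
bpa\mapsto\phi(p),\qquad\tr_V(c)\mapsto\tr\phi(p)\quad\text{where $c\equiv p\rho$ modulo $[\bar\cC,\bar\cC]$}.
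\]
Such a $p$ exists by Lemma \ref{lem.comm}, and the choice does not matter modulo $\ft$. The composite with the map to $\cO(\bar\fM(v))$ is the canonical one. By (I2) and (I3), its kernel in degrees at most $\min_iv_i$ is generated by the entries of
\[
(bpa)(bqa)-bp\rho qa\qquad\text{and by}\qquad\tr(bpa)-\tr_V(p\rho).
\]
These elements already vanish in $\cO(\bar Z)/\ft$, which proves injectivity.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cohen-Macaulay approximation and determinants}\label{sec.det}

Let $X^\circ$ be the punctured spectrum of $A$. For a local artinian $T$-algebra $B$ supported at $0$, put $\cA_B=\cA^\hs\ot_TB$ and let $X_B^\circ$ be its punctured spectrum. A deformation of a torsion-free $A$-module is locally free on $X_B^\circ$, so it has a determinant there. Since $A$ has depth two, $H^0(X_B^\circ,\cO)=\cA_B$.

\begin{lem}\label{lem.closed}
Let $\mathcal{K}$ be a line bundle on $X_B^\circ$ which is trivial on $X^\circ$. There is an ideal $J\subset B$ such that, for every local map $g\colon B\ra B'$ of such algebras, $g^*\mathcal{K}$ is trivial if and only if $g(J)=0$.
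\end{lem}
\begin{proof}
Units on $X_B^\circ$ lift along surjections of base rings. Hence trivialisations modulo $J_1$ and modulo $J_2$ can be adjusted so that they glue to one modulo $J_1\cap J_2$. Let $J$ be the smallest ideal modulo which $\mathcal{K}$ is trivial.

Suppose $g^*\mathcal{K}$ is trivial. To prove $g(J)=0$ we may, by Nakayama's lemma, assume that $\fm_BJ=0$ and $\fm_{B'}g(J)=0$. Then $\mathcal{K}$ is given by a class in $H^1(X^\circ,\cO)\ot J$. Since units lift, the image of this class in $H^1(X^\circ,\cO)\ot g(J)$ is zero. So $\mathcal{K}$ is trivial modulo $J\cap\ker g$, and $g(J)=0$ by minimality.
\end{proof}

Put $\cL=\bigotimes_{i\in I}(\det\cM_i)^{\ot(\nu,\alpha_i)}$. By (K1) it deforms $\det M$. Let $Z^{\det}$ be the closed subscheme of the completion $\hat Z$ at the origin which is defined by $\det\cN\cong\cL$. Its special fibre $\bar Z^{\det}$ is the locus where the determinant is constant.

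Let $N$ be a finite torsion-free $A$-module. In an MCM approximation $0\ra L\ra M\ra N\ra0$, the module $L$ has depth two and finite injective dimension, so it is free. In particular $\Ext^1_A(L,N)=0$. By \cite[7.5, 7.7]{ile}, relative approximation then gives a smooth map
\begin{equation}\label{eq.sigma}
\sigma_M\colon\Def^{\cA}_N\lra\Def^{\cA}_M.
\end{equation}
It preserves determinants, since every deformation of $L$ is free.

Suppose now that $N=\mathfrak{a}$ is an $\fm_A$-primary ideal. Let $\mathcal{I}$ be a deformation of $\mathfrak{a}$ over $B$ with trivial determinant. A trivialisation on $X_B^\circ$ extending the given one embeds $\mathcal{I}$ in $\cA_B$ with flat quotient, and the image does not depend on the choice. Conversely, the ideal of a flat deformation of $A/\mathfrak{a}$ is trivial on $X_B^\circ$. Thus
\begin{equation}\label{eq.hilb}
\text{the local Hilbert functor of $\mathfrak{a}$ is the subfunctor of $\Def^{\cA}_{\mathfrak{a}}$ where $\det$ is trivial.}
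\end{equation}

The next lemma is a relative version of the sequence $0\ra A\ra F\ra A\ra\CC\ra0$. Let $U^{(n)}$ be the framing which corresponds to $F^n$.

\begin{lem}\label{lem.fund}
Let $B$ be a commutative $\CC$-algebra and let $Q$ be an $\bar\cA\ot B$-module which is free of rank $n$ over $B$. Then there is a $B$-point $\phi$ of $\bar Z(U^{(n)})_{\mathrm{red}}$ and an exact sequence of $\bar\cA\ot B$-modules
\[
0\ra\bar\cA\ot Q\lra\Phi(\phi)\lra\bar\cA\ot Q\lra Q\ra0,
\]
where $\bar\cA$ acts on $\bar\cA\ot Q$ through the first factor.
\end{lem}
\begin{proof}
Put $Y=\bar\cE e_0\ot_{\bar\cA}Q$, so that $e_0Y=Q$. Define an $\bar\cR$-module $Y'$ by
\[
V_i=e_iY,\qquad U_i=\bigoplus_{h\colon0\ra i}Q,\qquad a_i=(h)_h,\qquad b_i=(\epsilon(h)h^*)_h.
\]
The relation $a_ib_i=\rho_i$ is the relation of $\bar\cE$ at $i$. The module $fY'$ is a $B$-point $\phi$ of $\bar Z(U^{(n)})$.

The complex $\Psi(Y')$ is obtained from $K(Y)$ by deleting the summands $\bar\cE e_0\ot Q$ in degrees $-1$ and $1$. So $e_0K(Y)$ has a filtration with the three quotients
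\[
(\bar\cA\ot Q)[1],\qquad e_0\Psi(Y')\simeq\Phi(\phi),\qquad(\bar\cA\ot Q)[-1].
\]
Since $e_0K(Y)$ resolves $Q$, we get the exact sequence.

By Theorem \ref{thm.trace} it remains to show that $\phi$ annihilates $\ft$. Suppose $p\rho\in[\bar\cC,\bar\cC]$. Then $\tr\phi(p)$ is the trace on $Q$ of the element
\[
g=\sum_{s(h)=0}\epsilon(h)h^*ph\in\bar\cA.
\]
Modulo $[\bar\cE,\bar\cE]$ we have $g\equiv p\sum_{s(h)=0}\epsilon(h)hh^*=p\rho\equiv0$. So $g=0$ by Lemma \ref{lem.comm}(i).
\end{proof}

\begin{thm}\label{thm.det}
We have $Z^{\det}=\hat Z_\nu$ and $\bar Z^{\det}=(\hat{\bar Z})_{\mathrm{red}}$.

Consequently, let $N$ be a finite torsion-free $A$-module whose MCM approximation has weight $\lambda$.
\begin{enumerate}
\item In a formal versal base of $\Def^{\cA}_N$, the locus where the determinant is $\cL$ is smooth over the completion of $\fM(\lambda-\nu)$ at the origin. In particular it is flat over $\fh$.
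\item In a formal versal base of $\Def^A_N$, the locus where the determinant is constant equals the reduced base.
\end{enumerate}
\end{thm}
\begin{proof}
By \eqref{eq.mult}, the determinant of $\cN$ becomes $\cL$ on $\Rep(\lambda-\nu)$. The graded inclusion $\cO(Z_\nu)\subset\cO(\Rep(\lambda-\nu))$ stays injective after completion. Hence $\hat Z_\nu\subseteq Z^{\det}$. We claim that
\begin{equation}\label{eq.claim}
\text{the ideal $\ft$ vanishes on $\bar Z^{\det}$.}
\end{equation}
Given the claim, Theorem \ref{thm.trace} shows that $\hat Z_\nu$ and $Z^{\det}$ have the same special fibre, namely the reduction of $\hat{\bar Z}$. Since $Z_\nu$ is flat over $\fh$, they are equal by Nakayama's lemma. Then (i) and (ii) follow from Theorem \ref{thm.vers} and the smoothness of \eqref{eq.sigma}.

To prove \eqref{eq.claim}, we first add the trivial deformation of the dual module $M^\vee$. This is given by the map $\phi\mapsto\phi\oplus0$ of Lusztig's schemes. It preserves the condition that the determinant is constant, and it pulls $\ft$ back to $\ft$. So we may assume that $\det M$ is trivial and $M\neq0$. By Bourbaki's theorem \cite[VII, \S4, no.~9]{bou} there is then an exact sequence
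\[
0\ra A^s\lra M\lra\mathfrak{a}\ra0
\]
with $\mathfrak{a}$ an $\fm_A$-primary ideal. This is an MCM approximation.

Let $R$ be the complete local ring of $\bar Z$ at the origin, and let $R^{\det}$ be its quotient which defines $\bar Z^{\det}$. Let $B$ be the complete local ring at $\mathfrak{a}$ of the Hilbert scheme of $\Spec\bar\cA$. Let $\mathcal{I}$ be the universal ideal over $B$, with quotient $Q$ of rank $n$. By \eqref{eq.sigma} and \eqref{eq.hilb}, the module $\sigma_M(\mathcal{I})$ is formally versal among the deformations of $M$ with trivial determinant. The base $R^{\det}$ is minimal for this problem. Hence \emph{every} map $R\ra B$ which induces $\sigma_M(\mathcal{I})$ factors through a formally smooth, and so injective, map $R^{\det}\ra B$.

Now apply Lemma \ref{lem.fund} to $Q$. The kernel of $\bar\cA\ot Q\ra Q$ is the sum of $\mathcal{I}$ and a free module, and $\Phi(\phi)$ is an extension of this kernel by a free module. The matrices $\phi(p)$ act nilpotently at the closed point. So the closed fibre of $\Phi(\phi)$ is an iterated extension of the $\bar\cM_i$, and is therefore MCM. By the uniqueness of relative approximations, $\Phi(\phi)$ and $\sigma_M(\mathcal{I})$ agree near the singular point up to free summands.

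But $\Phi(\phi)$ is pulled back from a flat family over a complete local ring $B'$ of $\bar Z(U^{(n)})_{\mathrm{red}}$, and $B'$ is reduced. By versality, that family is induced, up to free summands, by a map $R\ra B'$. This map annihilates the nilradical $\ft R$. So the composite $R\ra B'\ra B$ induces $\sigma_M(\mathcal{I})$ and annihilates $\ft$. Since $R^{\det}\ra B$ is injective, $\ft$ vanishes in $R^{\det}$. This proves \eqref{eq.claim}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An application to Hilbert schemes}\label{sec.hilb}

\begin{prop}\label{prop.hilb}
Let $\mathfrak{a}\subset A$ be an $\fm_A$-primary ideal of colength $n$ whose MCM approximation has weight $\lambda$. Then $\lambda\in\NN^I$. The complete local ring of $\Hilb^n(\Spec\cA/\fh)$ at $\mathfrak{a}$ is isomorphic, over $T$, to a power series ring over the complete local ring of $\fM(\lambda)$ at the origin.
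\end{prop}
\begin{proof}
The approximation has trivial determinant. By (K1), $\lambda$ lies in the root lattice, so $\nu=0$ and $\cL$ is trivial. Now combine \eqref{eq.hilb} with Theorem \ref{thm.det}(i).
\end{proof}

\begin{thm}\label{thm.hilb}
Let $\mathcal{Y}\ra S$ be a flat quasi-projective morphism of schemes of finite type over $\CC$. Suppose its closed fibres are surfaces with at most rational double points. Let $n\geq1$.
\begin{enumerate}
\item The morphism $\Hilb^n(\mathcal{Y}/S)\ra S$ is flat.
\item For a closed fibre $Y$, the scheme $\Hilb^n(Y)$ is reduced, normal and Gorenstein, with rational singularities.
\item If $Y$ is connected, then $\Hilb^n(Y)$ is irreducible of dimension $2n$.
\end{enumerate}
\end{thm}
\begin{proof}
Statements (i) and (ii) can be checked on complete local rings at closed points. The local Hilbert functor of a finite subscheme is the product over $S$ of the functors belonging to the points of its support. The factor at a smooth point of the fibre is smooth over $S$ \cite{fog}.

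At a rational double point, the completion of $\mathcal{Y}\ra S$ is a pull-back of the versal deformation over $\fh/W$. The Hilbert scheme of the versal deformation becomes flat at the point in question after the faithfully flat base change $\fh\ra\fh/W$, by Proposition \ref{prop.hilb} and Lemma \ref{lem.dom}. So it is flat there, and (i) follows.

Proposition \ref{prop.hilb} also shows that $\Hilb^n(Y)$ is formally isomorphic, at each closed point, to the product of an affine space and finitely many schemes $\bar\fM(\lambda)$. These are integral and normal by Lemma \ref{lem.dom}. Quiver varieties have symplectic singularities \cite{bs}, and symplectic singularities are rational and Gorenstein \cite{bea}. This gives (ii).

If $Y$ is connected, then so is $\Hilb^n(Y)$ \cite{fog}. Being normal, it is irreducible. It contains the open subset of $n$ distinct smooth points, which has dimension $2n$.
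\end{proof}

\begin{ex}
For an $A_1$ singularity and $\lambda=u\varpi$ with $u$ even, $\bar\fM(\lambda)$ is the variety of square-zero $u\times u$ matrices. So the Hilbert schemes of points on a nodal surface are formally products of affine spaces and closures of such nilpotent orbits. For $\mathfrak{a}=\fm_A$ and any Dynkin type, the approximation is $F$. Proposition \ref{prop.hilb} then identifies the completion of $Z_0$ with that of $\Hilb^1(\Spec\cA/\fh)=\Spec\cA$. This agrees with the description of the larger component in \cite[9.2--3]{ile}.
\end{ex}

\end{document}
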